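\documentclass[english]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}\newcommand{\E}{\mathbb E}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}
\newcommand{\cE}{\mathcal E}\newcommand{\cG}{\mathcal G}
\newcommand{\fa}{\mathfrak a}\newcommand{\fd}{\mathfrak d}\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}\newcommand{\fS}{\mathfrak S}\newcommand{\fE}{\mathfrak E}
\newcommand{\ord}{\operatorname{ord}}\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}}
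\numberwithin{equation}{section}

\begin{document}
\title{The reciprocity law for $K_3$ on curves with separated variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a smooth projective curve over a number field $F$. Beilinson's conjectures
predict that, up to torsion, the reciprocity law is the only constraint on the residues
of an element of $K_4(F(C))$. This is the weight $3$ analogue of Bloch's conjecture on
$SK_1(C)$. We prove it when $C$ is dominated by a component of a curve $p(x)=q(y)$. This
covers all elliptic, hyperelliptic, trigonal and tetragonal curves, over every number
field. We deduce that $K_3$ of an affine open subset of $C$ injects rationally into
$K_3(F(C))$. We also determine the part of $K_3\otimes\Q$ supported on closed points for
$K3$ surfaces and for abelian varieties of dimension at most $3$.
\end{abstract}
\maketitle

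\setcounter{section}{-1}
\section{Introduction}

Let $C$ be a smooth, projective, geometrically connected curve over a field $F$.
Quillen's localization sequence and the norm maps give a complex
\begin{equation}\label{rec}
K_{m+1}(F(C))\xrightarrow{\ \partial\ }\bigoplus_{P\in C}K_m(F(P))\xrightarrow{\ N\ }K_m(F),
\end{equation}
where $P$ runs over the closed points. For $m=1$, the identity $N\circ\partial=0$ is Weil's
reciprocity law. The complex is exact for $C=\mathbb P^1$. In general its homology is the
subgroup of $K_m(C)$ formed by the classes of norm zero supported on points. For $m=0$
this is $\Pic^0(C)$.

Now let $F$ be a number field. For even $m>0$ the middle term of \eqref{rec} is torsion,
by Borel's theorem \cite{Bor}. For $m=2n-1$ the homology is rationally spanned by norms of
products of a point of the Jacobian with an element of $K_{2n-1}$ of a number field. In the
conjectural category of mixed motives these products lie in
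$\mathrm{Ext}^2(\Q(0),h^1(C)(n+1))$, and Beilinson's conjectures predict that this group
vanishes (see \cite{Nek}). So \eqref{rec} should be exact up to torsion for all $m\geq1$.
For rings of integers in place of curves, the vanishing of the classes supported on points
is due to Bass--Milnor--Serre \cite{BMS} and Soul\'e \cite{Sou}.

The case $m=1$ was conjectured by Bloch \cite{Blo}. Class field theory and \'etale methods
give information on the finite quotients and the torsion of such groups (see \cite{Blo},
\cite{KS}, \cite{HS}), but they do not see the uniquely divisible part. For $m=3$,
Goncharov \cite{Gon95} and de Jeu \cite{dJ96}, \cite{dJ00} described $\partial$ in terms of
the dilogarithm. Their complexes have been used to construct unramified classes on modular
curves \cite{Bru} and on Fermat curves \cite{BLN}. Exactness asks instead for classes with
prescribed residues on divisors of infinite order. We know of no curve of positive genus
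for which it had been established. We prove the following result.

\begin{thm}\label{main}
Let $C$ be a smooth, projective, geometrically connected curve over a number field $F$.
Assume that $C_{\Qb}$ is dominated by an irreducible component of a curve $p(x)=q(y)$,
where $p$ and $q$ are nonconstant rational functions over $\Qb$. Then the sequence
\[
0\to K_4(C)_\Q\to K_4(F(C))_\Q\xrightarrow{\ \partial\ }\bigoplus_{P\in C}K_3(F(P))_\Q
\xrightarrow{\ N\ }K_3(F)_\Q\to0
\]
is exact. In particular, the product $\Pic^0(C)\otimes K_3(F)\to K_3(C)$ has torsion image.
\end{thm}

The hypothesis holds for every cyclic cover of $\mathbb P^1$ and every curve of gonality at
most $4$, hence for every curve of genus at most $6$. The theorem is unconditional. We do
not treat arbitrary curves, nor other values of $m$.

We decompose the symbol $(x-a)\wedge h\wedge(y-b)$, where $h$ is a polynomial in
$p(x)=q(y)$, once on the $x$-line and once on the $y$-line. Comparing two decompositions of
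one symbol is also how cocycles are produced in \cite{Lal} and \cite{Tri}. Here it turns an
obstruction to exactness into an identity between dilogarithms and unknown homomorphisms
$\Qb^\times\to\R$. We take $h$ at random and keep the points where its value is a product
of small primes. Averaging then removes the unknown homomorphisms, much as in Erd\H{o}s's
characterization of the logarithm among additive functions \cite{Erd}, and the monodromy of
the dilogarithm shows that the obstruction vanishes. Numbers with small prime factors were
used to find relations between polylogarithms by Zagier \cite{Zag}. We also use Linnik's
large sieve argument for exceptional characters, the $W$-trick of \cite{GT}, and averaging
over polynomials as in \cite{BST}.

The article has five further sections. In Section \ref{sec1} we derive the functional
equation. In Section \ref{sec2} we study the values of random binary forms, and in Section
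\ref{sec3} we use them to construct multiplicative relations. We prove Theorem \ref{main}
in Section \ref{sec4} and give applications in Section \ref{sec5}.

\section{Goncharov's complex and a functional equation}\label{sec1}

In this section we reduce Theorem \ref{main} to a statement about real functions on the
algebraic points of $C$. All $K$-groups, tensor products and exterior powers are taken with
rational coefficients.

\subsection{The weight 3 complex}
For a field $L$, let $B_2(L)$ be the quotient of $\Q[\mathbb P^1(L)]$ by the five-term
relations and by $\{0\},\{1\},\{\infty\}$. Let $B(L)$ be the kernel of
$\delta:\{u\}\mapsto(1-u)\wedge u$, and let $D$ be the Bloch--Wigner dilogarithm.

\begin{thm}[Suslin \cite{Sus}, Borel \cite{Bor}]\label{borel}
For a number field $L$, there is a natural isomorphism $B(L)\simeq K_3(L)$. In particular
$B$ satisfies Galois descent. The map $\beta\mapsto(D(\sigma\beta))_\sigma$ identifies
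$B(L)\otimes\R$ with the space of real functions on $\Hom(L,\C)$ which are odd under
complex conjugation.
\end{thm}

Let $K$ be the function field of a smooth projective curve over $\Qb$. On
$B_2(K)\otimes K^\times$ we have the maps
\[
d(\{u\}\otimes g)=(1-u)\wedge u\wedge g,\qquad
\partial_P(\{u\}\otimes g)=\ord_P(g)\{u(P)\}\in B_2(\Qb).
\]
The composite of $d$ with the tame symbol $\bigwedge^3K^\times\to\bigwedge^2\Qb^\times$ at
$P$ is $\delta\circ\partial_P$ (see \cite{Gon95}).

\begin{thm}[de Jeu {\cite[\S5]{dJ96}, \cite[\S5]{dJ00}}]\label{dejeu}
If $d\xi=0$, then $(\partial_P\xi)_P\in\bigoplus_PK_3(\Qb)$ lies in $\partial K_4(K)$.
\end{thm}

More precisely, over a number field of definition, de Jeu attaches to $\xi$ a class in $K_4$
whose residue is $\pm2(\partial_P\xi)_P$ modulo residues of elements of
$K_3(\Qb)\cdot K^\times$. We also need the Chow dilogarithm, which is the integral over the
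curve of the weight $3$ regulator form. Stokes' theorem gives the following property.

\begin{thm}[Goncharov {\cite[\S6]{Gon05}}]\label{chow}
For a smooth projective complex curve $X$, there is a linear form on
$\bigwedge^3\C(X)^\times$ which sends $(1-u)\wedge u\wedge g$ to $\sum_z\ord_z(g)D(u(z))$.
\end{thm}

\subsection{Reciprocity functions}
Let $C$ be defined over a totally imaginary field $F$ of degree $2r$, and put $K=\Qb(C)$.
Write $C(\C)=\coprod_{\sigma:F\to\C}C_\sigma(\C)$. Give $\Hom(\Qb,\C)$ the Galois invariant
measure of total mass $r$.

\begin{definition}
A \emph{reciprocity function} is a real function $w$ on the algebraic points of $C(\C)$,
odd under complex conjugation, for which there is a linear map
$\varphi:\bigwedge^3K^\times\to\R$ such that
\begin{equation}\label{recfun}
\varphi((1-u)\wedge u\wedge g)=\int_{\Hom(\Qb,\C)}\ \sum_{P\in C(\Qb)}
\ord_P(g)\,w(\sigma P)\,D(\sigma u(P))\,d\sigma .
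\end{equation}
\end{definition}

\begin{lm}\label{dual}
Let $P,P'\in C(F)$. Suppose that $w(\sigma P)=w(\sigma P')$ for every reciprocity function
$w$ and every $\sigma$. Then $([P]-[P'])\cdot K_3(F)=0$ in $K_3(C_{\Qb})$.
\end{lm}

\begin{proof}
Let $\beta\in B(F)$. By Theorem \ref{dejeu}, it suffices to show that
$(0,([P]-[P'])\otimes\beta)$ lies in the image of $(d,\partial)$. Suppose not. Then some
linear form $(\varphi,-(\psi_Q)_Q)$ on $\bigwedge^3K^\times\oplus\bigoplus_QB_2(\Qb)$
vanishes on the image but not on this element. All Galois orbits are finite, so after
averaging we may assume that the form is invariant under $\mathrm{Gal}(\Qb/F)$.

The restriction of $\psi_Q$ to $B(\Qb)$ then factors through the projection onto
$B(F(Q))$. By Theorem \ref{borel}, it equals $\int w(\sigma Q)D(\sigma\,\cdot)\,d\sigma$
for a unique odd function $w$. On $B_2(\Qb)$, the difference between $\psi_Q$ and this
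integral factors through $\delta$. Using the tame symbols, we absorb these differences in
$\varphi$. Thus $w$ is a reciprocity function and
$\int(w(\sigma P)-w(\sigma P'))D(\sigma\beta)\,d\sigma\neq0$, a contradiction.
\end{proof}

\begin{lm}\label{sumzero}
Let $x\in F(C)$ be nonconstant. Every reciprocity function is the sum of a locally constant
function and a reciprocity function whose sum over the divisor $x^{-1}(\sigma a)$ of
$C_\sigma$ is zero, for all $a\in F$ and all $\sigma$.
\end{lm}

\begin{proof}
Apply \eqref{recfun} to $\beta\otimes\frac{x-a}{x-a'}$ with $\beta\in B(F)$. By Theorem
\ref{borel}, the sum of $w$ over $x^{-1}(\sigma a)$ does not depend on $a$. By Theorem
\ref{chow}, odd locally constant functions are reciprocity functions. We subtract one of
them.
\end{proof}

\subsection{Two decompositions of a symbol}\label{twodec}
Assume now that $K=\Qb(x,y)$, where $p(x)=q(y)=t$. Let $\Sigma$ be the finite set formed by
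$\infty$, $p(\infty)$, $q(\infty)$ and the critical values of $p$ and $q$. Over$\mathbb P^1\setminus\Sigma$, the curve $C$ is a connected component of the fibre product of
two unramified covers.

Fix a fibre of $x$ on which $t\notin\Sigma$. After enlarging $F$ and making affine changes
of $x,y,t$, we may assume that this fibre is $x=0$ and that
\[
p=\frac{p_1(x,1)}{p_2(x,1)},\qquad q=\frac{q_1(y,1)}{q_2(y,1)},\qquad p_i(0,1)=q_i(0,1)=1.
\]
Here $p_1,p_2$ are coprime binary forms of degree $\deg p$ over $\cO=\cO_F$, and likewise
for $q$. From now on $\sigma$ runs over $r$ pairwise non-conjugate embeddings of $F$. We view
$F$ in $\C^r$ and write $a_\sigma$ for the coordinates of $a$.

Let $(w,\varphi)$ satisfy \eqref{recfun}. Put $\Phi(c;a,b)=\varphi(c\wedge(x-a)\wedge(y-b))$ and
\begin{equation}\label{Rw}
R_w(a,b,h)=\sum_\sigma\Big[\sum_{y(z)=b_\sigma}w(z)\sum_\xi
D\Big(\frac{x(z)-a_\sigma}{x(z)-\xi}\Big)
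+\sum_{x(z)=a_\sigma}w(z)\sum_\eta D\Big(\frac{y(z)-b_\sigma}{y(z)-\eta}\Big)\Big].
\end{equation}
Here $z\in C_\sigma(\C)$, and $\xi,\eta$ run over the zeros of $\sigma(h\circ p)$ and
$\sigma(h\circ q)$ respectively.

\begin{lm}\label{funeq}
Let $h\in F[t]$ have degree $8$ and simple roots outside $\Sigma$. Let $a,b\in F$ be such
that $p(a)$ and $q(b)$ are neither roots of $h$ nor in $\Sigma$. Then, modulo functions of
only two of the variables $a,b,h$, we have
\[
\Phi(h(p(a));a,b)-\Phi(h(q(b));a,b)-R_w(a,b,h)\equiv
\sum_{h(p(x'))=0}\Phi(a-x';x',b)-\sum_{h(q(y'))=0}\Phi(b-y';a,y').
\]
\end{lm}

\begin{proof}
We have $h(p(x))=c\prod(x-x')/p_2(x,1)^8$ for some $c\in F^\times$, and
\[
(x-a)\wedge(x-x')=\delta\Big\{\frac{x-a}{x-x'}\Big\}-(a-x')\wedge(x-a)+(a-x')\wedge(x-x').
\]
Hence $\varphi((x-a)\wedge h\wedge(y-b))$ is congruent to
$-\Phi(h(p(a));a,b)+\sum\Phi(a-x';x',b)$ plus the first half of \eqref{Rw}. We have used
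that the terms coming from $p_2$ do not involve $h$, and that those coming from the poles of
$y-b$ do not involve $b$. Exchanging the roles of $x$ and $y$ changes the sign of the
symbol. Adding the two congruences gives the lemma.
\end{proof}

\section{Values of random binary forms}\label{sec2}

In this section we show that the values of a random form at a few points factor
independently. All asymptotic notation refers to a real parameter $Z\to\infty$. We describe
the $X$-side. The $Y$-side is obtained by using $y,q$ and primes of size $Z^2$ in place of
$x,p$ and primes of size $Z$.

\subsection{Products of primes in residue classes}
Choose closed polydiscs $\Omega_X,\Omega_Y\subset\C^r$, and a ball $\cU$ in the space of
binary forms $h$ of degree $8$ over $\C^r$. We require that, for each $\sigma$, the following
sets be pairwise disjoint: $p(\Omega_X)$, $q(\Omega_Y)$, $\{1\}$, $\Sigma$, and the eight
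sets swept out by the roots of $h(t,1)$ for $h\in\overline\cU$. Put
\[
n_h(x)=h(p_1(x,1),p_2(x,1)),\qquad \ell_\sigma(x)=\log|n_h(x)_\sigma|.
\]

Let $A=\{z\in\C^r:\frac12\leq|z_\sigma|\leq2\}$. The sets $A,\Omega_X,\Omega_Y$ carry their
normalized Lebesgue measures. Let $f_l$ be the Lebesgue density of a product of $l$
independent points of $A$. Let $\pi^l_s$ be the law of these points conditioned on their
product being $s$. Below, $s$ stays in a fixed compact subset of $(\C^\times)^r$ and $l$ is
large. Then $f_l(s)>0$, and any one or two coordinates have a continuous positive density
under $\pi_s^l$.

Let $W$ be the largest factorial not exceeding $\log Z$. Let $\cP=\cP_X$ be the set of prime
elements $\alpha\equiv1\bmod W$ of $\cO$ whose \emph{position} $\alpha/Z$ lies in $A$. For
large $Z$, no two of them are associates. We use Mitsui's prime number theorem \cite{Mit} in
the following form. Fix $c>0$. If $N\fq\leq(\log Z)^c$, then the number of prime elements in
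an invertible class modulo $\fq$, with position in a product of annular sectors $S\subset A$, is
\[
\frac{c_F}{|(\cO/\fq)^\times|}\int_{ZS}\frac{dz}{\log Nz}+O\big(Z^{2r}e^{-c'\sqrt{\log Z}}\big).
\]

For $n\in1+W\cO$, let $\nu_l(n)$ be the measure on the ordered factorizations
$n=\alpha_1\cdots\alpha_l$, with $\alpha_i\in\cP$, which gives each of them the mass
\[
Z^{2rl}\big/\big(|\cP|^l\,\mathrm{covol}(W\cO)\,f_l(n/Z^l)\big).
\]
We write $\nu_l(n;g)$ for the integral of a continuous function $g$ of the positions. For
$0\neq M\in\cO$, put $\fS(M)=\prod_{\fp\mid M,\ \fp\nmid W}(1-1/N\fp)^{-1}$.

\begin{lm}\label{equi}
Fix positive integers $C_0$ and $A_0$, and finitely many large values of $l>8C_0+2$. There
is a set $\fE$ of $(\log Z)^{O(1)}$ ideals, whose norms are at most $Z^{C_0}$ and exceed
every fixed power of $\log Z$, with the following property.

Suppose that $N(WM)\leq Z^{C_0}$, that no ideal of $\fE$ divides $WM$, and that
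$n_0\equiv1\bmod W$ is prime to $M$. Consider the $n\equiv n_0\bmod WM$ such that $n/Z^l$
lies in a polydisc with centre $s$ and radii between $(\log Z)^{-10A_0}$ and
$(\log Z)^{-1}$. Then the mean of $\nu_l(n;g)$ over these $n$ is $\fS(M)(\pi^l_s(g)+o(1))$.
\end{lm}

\begin{proof}
Cut $A$ into products of sectors with sides $\asymp(\log Z)^{-11A_0}$. For such a cell $S$
and a character $\chi$ of a group $(\cO/\fq)^\times$, put
$\hat S(\chi)=\E_{\alpha\in\cP}\,\chi(\alpha)1_S(\alpha/Z)$. Let $j=4C_0+1$.

There are $O(Z^{2C_0})$ primitive characters with $N\fq\leq Z^{C_0}$. If $\chi\neq\chi'$
are two of them, then $\chi\overline{\chi'}$ has mean zero and an integer period at most
$Z^{2C_0}$. Hence their Gram matrix on a box of side $\asymp Z^j$ has norm $O(Z^{2rj})$. An
element of $\cO$ has at most $j!$ factorizations into $j$ primes of $\cP$. Therefore
\begin{equation}\label{sieve}
\sum_S\sum_\chi|\hat S(\chi)|^{2j}\leq(\log Z)^{O(1)}.
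\end{equation}
Let $\fE$ be the set of conductors $\fq\nmid W$ of those $\chi$ for which some
$|\hat S(\chi)|$ exceeds $(\log Z)^{-A_1}$, where $A_1$ is a large constant. Its cardinality
is bounded by \eqref{sieve}, and its norms are large by Mitsui's theorem.

Now choose cells $S_1,\dots,S_l$, and detect the congruence $\alpha_1\cdots\alpha_l\equiv n_0$
with the characters modulo $WM$. Those induced from the modulus $W$ contribute the proportion
$\fS(M)/N(M)$ of the tuples. Replacing a character by the primitive one changes $\hat S$ by
$O(Z^{-1})$. So by \eqref{sieve} and $l>2j$, the other characters give a relative error
$o(1)$ if $A_1$ is large enough. It remains to sum over the tuples of cells.
\end{proof}

We enlarge $\fE$ so that it serves both sides. We delete from $\cP_X$ and $\cP_Y$ the
$(\log Z)^{O(1)}$ primes dividing an ideal of $\fE$. This does not affect the lemma.

\subsection{The points}
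Choose a prime element $v\equiv1\bmod W$, dividing no ideal of $\fE$, with $v/Z^{12}\to1$. Put
\[
\cX_1=\{u/v\in\Omega_X:\ u\in W\cO,\ v\nmid u\},
\]
and define $\cY\subset\Omega_Y$ in the same way. On the $X$-side only, we add two
\emph{special points}. They are $a_0=0$ and a point $a_2=u/v^2\in\Omega_X$ with $u\in W\cO$
and $v\nmid u$, to be chosen below. Put $\cX=\cX_1\cup\{a_0,a_2\}$.

To $a=u/v^{j}$, with $j=j(a)\in\{0,1,2\}$, we attach the vector
$\mathbf a=(p_1(u,v^j),p_2(u,v^j))$. It is congruent to $(1,1)$ modulo $W$. It is primitive,
because the resultant of $p_1$ and $p_2$ divides $W$ for large $Z$. For points on either
side, write $[a,a']=\det(\mathbf a,\mathbf a')$.

We fix $C_0$ so that $Z^{C_0}$ bounds the norm of any product of $W$, five primes of
$\cP_X\cup\cP_Y$ and six such determinants. We then fix an even integer $k_0$, large in terms
of all the previous data. We consider the binary forms $H(U,V)\equiv U^8\bmod W$ of degree $8$
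over $\cO$ such that $h=H/Z^{k_0}$ lies in $\cU$. Put
\[
k(a)=k_0+96\,j(a)\deg p\quad(a\in\cX),\qquad k(b)=(k_0+96\deg q)/2\quad(b\in\cY).
\]
Then $H(\mathbf a)/Z^{k(a)}=n_h(a)+o(1)$, and we shall factor $H(\mathbf a)$ into $k(a)$
primes. All the measures $\nu_l$ which occur have mass at most $L$, a fixed power of $\log Z$.

We call a pair of points \emph{bad} in either of two cases:
\begin{itemize}
\item their $t$-values are within $(\log Z)^{-A_0}$ of each other at some $\sigma$;
\item $N\gcd([a,a'],\fq)\geq N\fq^{1/10}$ for some $\fq\in\fE$.
\end{itemize}
A \emph{class} is the subset of $\cX_1$ (or $\cY$) defined by a congruence modulo a product
$\gamma$ of at most two distinct primes of $\cP_X$ (or $\cP_Y$).

\begin{lm}\label{sparse}
Let $A_0$ be large. Fix a point $a'$, and let $a$ be uniform in a class. Then $(a,a')$ is bad
with probability at most $L^{-10}$. On the remaining pairs, $\fS([a,a'])$ tends to $1$ in
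every fixed moment. Both statements are uniform in $a'$ and in the class.
\end{lm}

\begin{proof}
The numerators in the class are $u_0+W\gamma m$, and $[a,a']$ is a polynomial in $m$ of degree
at most $\deg p$. Its content divides $\mathrm{Res}(p_1,p_2)(W\gamma v)^{\deg p}$. Let $\fd$
be prime to $\gamma v$. Suppose that $\fd$ divides the values at $1+\deg p$ points $m$ of a box
of side $T$. Lagrange interpolation gives $N\fd\ll(TW)^{O(1)}$, and $W$ can be omitted if $\fd$
is prime to $W$. Cutting the class into boxes, we find $c>0$ such that
\[
\mathrm{Prob}(\fd\mid[a,a'])\ll W^{O(1)}N\fd^{-c}+Z^{-c},
\]
again without $W$ if $\fd$ is prime to $W$.

We sum this over the large divisors of the ideals of $\fE$. The second kind of badness then has
probability smaller than any fixed power of $1/\log Z$. The first kind has probability
$O((\log Z)^{-A_0})$. For the moments, the primes dividing $\gamma v$ are negligible. Expanding
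the Euler product over the other primes gives
$1+O\big(\sum_{\fd\neq1,\,(\fd,W)=1}N\fd^{-1-c/2}\big)+o(1)=1+o(1)$.
\end{proof}

The same proof, with $v^2$ in place of $v$, lets us choose $a_2$ so that $(a_0,a_2)$ is not
bad. We delete from $\cP_X$ and $\cP_Y$ the $O(1)$ primes dividing $[a_0,a_2]$. We declare
$(a_0,b)$ and $(a_2,b)$ both bad if one of them is.

\subsection{Correlations}
Take points $x_1,\dots,x_s\in\cX\cup\cY$, with $s\leq7$, no two of which form a bad pair. Take
at most five distinct primes of $\cP_X\cup\cP_Y$, called \emph{marks}. Attach each mark to a
nonempty set of the points on its own side. If $\alpha$ is attached to $x_i$, we assume that
$\alpha\mid[x_i,x_j]$ exactly when $\alpha$ is attached to $x_j$.

Let $\gamma_i$ be the product of the marks at $x_i$, and $\zeta_i$ the product of their
positions. Let $l_i$ be $k(x_i)$ minus their number. Write $\E_H$ for the sum over the $H$ such
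that $\gamma_i\mid H(\mathbf x_i)$ for all $i$, normalized as a Riemann sum for $\int dh$.

\begin{lm}\label{corr}
Let $g_0,\dots,g_s$ be continuous, with $g_0$ compactly supported in $\cU$. Uniformly in the
points and the marks, we have
\[
\E_H\,g_0(h)\prod_i\nu_{l_i}\Big(\frac{H(\mathbf x_i)}{\gamma_i};g_i\Big)
=\prod_i\fS\Big(\prod_{j<i}[x_j,x_i]\Big)\cdot
\Big(\int g_0(h)\prod_i\pi^{l_i}_{n_h(x_i)/\zeta_i}(g_i)\,dh+o(1)\Big).
\]
The same holds if the last few indices $i$ are omitted from the three products.
\end{lm}

\begin{proof}
We may assume that $g_i\geq0$. We remove the factors $\nu$ one at a time, starting from the
last. Let $\gamma$ be the product of all the marks, and let
$\Lambda=\prod_{j<s}\det(\mathbf x_j,\cdot)$. Since $\mathbf x_s$ is primitive, every $m\in\cO$
is the value at $\mathbf x_s$ of an integral form $G_m$ of degree $9-s$. Reducing $G_m$ modulo
the multiples of $\det(\mathbf x_s,\cdot)$, we get
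$\|G_m\|\ll|m|\,\|\mathbf x_s\|^{s-9}+\|\mathbf x_s\|$.

Replace $H$ by $H+W\gamma\Lambda G_m$ and average over $m$ in a polydisc, whose size is chosen
so that $h$ moves by $O((\log Z)^{-2})$. This preserves the divisibility conditions and the
values at $\mathbf x_j$ for $j<s$. The number $H(\mathbf x_s)/\gamma_s$ runs through a residue
class modulo $WM$, where $M=\Lambda(\mathbf x_s)\gamma/\gamma_s$. Since no pair is bad, it runs
through a polydisc as in Lemma \ref{equi}, and no ideal of $\fE$ divides $WM$.

We check that this residue class is almost always prime to $M$. A prime of norm less than $Z$
which divides $[x_j,x_s]$ and $H(\mathbf x_s)$ also divides $H(\mathbf x_j)$, and then the
$j$-th factor vanishes. There are $O(1)$ other primes dividing $M$. By the hypothesis on the
marks, each divides $H(\mathbf x_s)/\gamma_s$ for a proportion $O(1/Z)$ of the $H$. This is
negligible, since $\nu\leq L$.

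So Lemma \ref{equi} replaces the last factor by
$\fS(\Lambda(\mathbf x_s))\,\pi^{l_s}_{n_h(x_s)/\zeta_s}(g_s)$. The error is
$o(\fS(\Lambda(\mathbf x_s)))$ times a mean of the same kind with one factor fewer. We conclude
by induction.
\end{proof}

We shall average this lemma over points in classes and over marks. The choices violating its
hypotheses have probability $O(L^{-10})$, so they are negligible. By Lemma \ref{sparse}, the
factors $\fS$ belonging to the averaged points may be replaced by $1$. Factorizations with a
repeated prime are also negligible, and we discard them from now on.

\section{Multiplicative relations}\label{sec3}

In this section we construct linear combinations of points which annihilate the right-hand side
of Lemma \ref{funeq}.

\subsection{Cycles}
Fix $H$. A \emph{factorization} $e$ is a point $a\in\cX$ together with an ordered expression of
$H(\mathbf a)$ as a product of $k(a)$ distinct primes $\alpha_i\in\cP$. A \emph{root} is a pair
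$\fa=(\alpha,\xi)$ with $\alpha\in\cP$, $\xi\in\cO/\alpha$ and
$H(p_1(\xi,1),p_2(\xi,1))\equiv0\bmod\alpha$. The roots of $e$ are
$\fa_i=(\alpha_i,a\bmod\alpha_i)$.

Let $V_X(h)$ be the real span of $1$ and of the functions $\log|x_\sigma-\xi|$, where $\xi$ is
a zero of $n_h(x)_\sigma$. These functions are linearly independent on $\Omega_X$. The space
$V_X(h)$ contains the $\ell_\sigma$, and $\bigcap_{h\in\cU}V_X(h)=\R$.

\begin{definition}
A \emph{cycle} is a real measure on the factorizations which annihilates $j(a)$ and all the
functions
\[
\Theta(e)=f(a)+\sum_i\theta(\fa_i),
\]
where $f\in V_X(h)$ and $\theta$ is any real function on the roots.
\end{definition}

\begin{lm}\label{cycle}
Let $c$ be a cycle, and let $x'\in\Qb$ be a zero of $H(p(x),1)$. Then
$\sum_ec(e)\otimes(a-x')=0$ in $\R\otimes\Qb^\times$.
\end{lm}

\begin{proof}
Let $\fp$ be a prime of the splitting field, and write $a=u/v^j$. Put
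\[
\epsilon(a,x')=\ord_\fp(u-v^jx')-\min(0,\ord_\fp x')\geq0 .
\]
Gauss's lemma gives $\sum_{x'}\epsilon(a,x')\leq\ord_\fp H(\mathbf a)$. So $\epsilon=0$ unless
$\fp$ divides some $\alpha_i$. In that case $\epsilon\leq\ord_\fp\alpha_i$, so $\epsilon$ is
determined by $\fa_i$. Hence $c$ annihilates $\ord_\fp(a-x')$. It also annihilates all the
archimedean logarithms of $a-x'$. We conclude by Dirichlet's unit theorem.
\end{proof}

Consider real functions $\psi(a,b)$, $\Psi_X(a,b,\alpha)$ and $\Psi_Y(a,b,\alpha')$ on
$\cX\times\cY$, $\cX\times\cY\times\cP_X$ and $\cX\times\cY\times\cP_Y$. Consider also real
numbers $w(z)$, indexed by the points of the curves $C_\sigma$ above $\cX$ and $\cY$, with sum
zero on each fibre above $\cX$. For factorizations $e,e'$ on the two sides, put
\begin{equation}\label{T}
T(e,e')=\psi(a,b)+\sum_i\Psi_X(a,b,\alpha_i)+\sum_i\Psi_Y(a,b,\alpha_i')-R_w(a,b,h).
\end{equation}
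We call these data a \emph{solution} if $(c\otimes c')(T)=0$ for every $H$ and all cycles
$c,c'$ on the two sides. By Lemmas \ref{funeq} and \ref{cycle}, a reciprocity function
normalized as in Lemma \ref{sumzero} gives a solution, with $\Psi_X=\Phi$ and $\Psi_Y=-\Phi$.
Our aim is the following result.

\begin{prop}\label{key}
For large $Z$, every solution has $w=0$.
\end{prop}

\subsection{Typical forms}\label{typical}
Let $a$ be a point of $\cX_1$, or the formal point $*=\frac12(a_0+a_2)$. Let $b\in\cY$ be such
that $(a,b)$ is not bad. We call these the \emph{base points}. A \emph{sample} is a form $H$
together with a factorization at each base point. We give it a probability proportional to
$g_0(h)g_1\prod\nu$. Here $g_0\geq0$ is continuous, nonzero and compactly supported in $\cU$,
and $g_1>0$ is a continuous function of the positions of the primes. We also allow ourselves to
prescribe the first prime at one base point, provided that it divides no determinant of two
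base points. All estimates below are uniform in the base points and in this prime.

Let $\Delta$ be the Dirac mass at the base factorization on the $X$-side. If $a=*$, then
$\Delta$ is the mean of the two Dirac masses, and a sum over the base primes means half the sum
over both factorizations. With this convention $*$ has $j=1$ and $k$ primes, where $k$ is the
common value of $k(x)$ on $\cX_1$.

Let $\rho$ be the measure giving mass $1/|\cP|$ to every root. For $\fa=(\alpha,\xi)$, put
\[
\mu=\E_{x\in\cX_1}\,\nu_k(H(\mathbf x)),\qquad
\mu_\fa=\E_{x\in\cX_1,\ x\equiv\xi\,(\alpha)}\ \nu_{k-1}(H(\mathbf x)/\alpha).
\]
We regard $\mu_\fa$ as a measure on the factorizations whose first root is $\fa$.

\begin{lm}\label{typ}
With probability $1-o(1)$, there is a set $\cG$ of roots, containing the base roots, with the
following properties.
\begin{enumerate}
\item The complement of $\cG$ has $\rho$-mass $o(1)$. The positions are asymptotically
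distributed according to $dz$ under $\rho$, and according to $dx\,\pi^k_{n_h(x)}$ under $\mu$.
\item Under $\mu$, the law of $(x,\fa_1,\fa_2)$ is asymptotically $dx\,\rho\,\rho$ times the
density of $(z_1,z_2)$ for $\pi^k_{n_h(x)}$. Under $\mu_\fa$, for $\fa\in\cG$ of position $z$,
the law of $(x,\fa_2)$ is asymptotically $dx\,\rho$ times the density of one coordinate for
$\pi^{k-1}_{n_h(x)/z}$. This holds against a fixed continuous function of $x$ times an arbitrary
function of the roots bounded by $1$, uniformly in the latter and in $\fa$.
\item Let $\cE$ be the set of factorizations at points $x\in\cX_1$ such that $(x,b)$ is not bad
and all the roots lie in $\cG$. Then $\cE$ has mass $1+o(1)$ for $\mu$ and for every $\mu_\fa$
with $\fa\in\cG$.
\end{enumerate}
\end{lm}

\begin{proof}
For two roots with distinct primes, and $g$ continuous, put
\[
X(\fa_1,\fa_2)=\E_{x\equiv\xi_1(\alpha_1),\ x\equiv\xi_2(\alpha_2)}\
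g(x)\big(\nu_{k-2}(H(\mathbf x)/\alpha_1\alpha_2;1)-1\big).
\]
Expand the square. Apply Lemma \ref{corr} to the base points and to two points of the class,
with the marks $\alpha_1,\alpha_2$. The main terms cancel, so $\iint X^2\,d\rho\,d\rho$ has
expectation $o(1)$. The same holds for $\int X(\fa_1,\cdot)^2\,d\rho$ when $\fa_1$ is a base
root; in that case $\alpha_1$ is also attached to its base point.

The same variance computation, without these marks and with a test function of the positions,
gives (1) for $\mu$. It gives (1) for $\rho$ when the factors $\nu$ at the two auxiliary points
are omitted and each carries its own mark. Now (2) follows from Markov's inequality and a
diagonal argument over a countable dense set of test functions. Finally, (3) follows from (1),
(2), Lemma \ref{sparse} and the bound $\nu\leq L$.
\end{proof}

We call a sample \emph{typical} if these properties hold on both sides.

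\begin{lm}\label{fred}
Let $l$ be large.
\begin{enumerate}
\item Let $\theta\in L^\infty(A)$. If $\sum\theta(z_i)$ is constant $\pi^l_s$-almost everywhere,
then $\theta$ is an affine function of the $\log|z_\sigma|$.
\item Let $\phi$ be continuous on $A$, with $\int\phi\cdot(l\log|z_\sigma|-\log|s_\sigma|)\,dz=0$
for all $\sigma$. Then there is a continuous $\theta$, depending continuously on $(s,\phi)$, such
that the sum of the $l$ marginals of $\big(\sum\theta(z_i)\big)\pi_s^l$ is $\phi\,dz$.
\end{enumerate}
\end{lm}

\begin{proof}
In (1), conditioning on $z_1$ shows that $\theta$ is continuous. Then $\theta(z_1)+\theta(z_2)$
depends only on $z_1z_2$. So $\theta$ is locally affine in the $\log|z_\sigma|$ and the
$\arg z_\sigma$. The arguments cannot occur, since $\theta$ is single-valued on $A$.

In (2), the map $\theta\mapsto\phi$ is multiplication by a positive function plus an integral
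operator with a continuous symmetric kernel. By (1), its null space is spanned by the $r$
functions $l\log|z_\sigma|-\log|s_\sigma|$. The Fredholm alternative gives $\theta$. Continuity
follows because the null space has constant dimension.
\end{proof}

We can move $1$ and the $\ell_\sigma$ from $f$ to $\theta$ without changing $\Theta$ on $\cE$, or
changing $\Delta(\Theta)$. So we may assume that $f$ is orthogonal to these functions in
$L^2(\Omega_X)$. From now on we restrict $\mu$ and the $\mu_\fa$ to $\cE$.

\begin{lm}\label{apriori}
For a typical sample and $\fa\in\cG$, we have
\[
\|f\|_\infty\ll\mu(|\Theta|),\qquad |\theta(\fa)|\ll\mu(|\Theta|)+\mu_\fa(|\Theta|).
\]
\end{lm}

\begin{proof}
Fix a small $\eta>0$. Let $\tau$ be the least number such that $\|f\|_\infty\leq\tau$ and
$\rho(|\theta|>\tau)\leq\eta$. By Lemma \ref{typ}, the factorizations whose other $k-1$ roots
satisfy $|\theta|\leq\tau$ have $\mu_\fa$-mass at least $\frac12$. Hence
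\begin{equation}\label{tail}
|\theta(\fa)|\leq k\tau+2\mu_\fa(|\Theta|).
\end{equation}

It remains to prove that $\tau\ll\mu(|\Theta|)$. Otherwise there is a sequence along which
$\tau=1$, $\mu(|\Theta|)\to0$, and $h$ and $f$ converge. Then $\mu_\fa(|\Theta|)\to0$ in
$\rho$-measure. By \eqref{tail}, $|\theta|\leq k+1$ outside a set of mass $o(1)$. Discard the
factorizations having a root in this set, and integrate $\Theta$ against $\mu_\fa$. By Lemma
\ref{typ}(2), $\theta(\fa)$ agrees, up to $o(1)$ in measure, with a function of its position
taken from a bounded equicontinuous family.

Along a subsequence these functions converge to some $\theta_\infty$. By Lemma \ref{typ}(1), we
have $f(x)+\sum\theta_\infty(z_i)=0$ whenever $\prod z_i=n_h(x)$. By Lemma \ref{fred}(1), $f$ is
a linear combination of $1$ and the $\ell_\sigma$. So $f=0$, and then $\theta_\infty=0$. This
contradicts $\tau=1$.
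\end{proof}

\subsection{A cycle through the base point}
Let $m_h(a,x)$ be the reproducing kernel of $V_X(h)\subset L^2(\Omega_X)$, so that
$f(a)=\int m_h(a,x)f(x)\,dx$ for $f\in V_X(h)$. Let $u^l_s$ be the density of the sum of the
marginals of $\pi^l_s$. Let $\fa_i$ be the base roots and $z_i$ their positions. Put
\begin{equation}\label{phi}
\phi_x=\sum_iu^{k-1}_{n_h(x)/z_i}-m_h(a,x)\,u^k_{n_h(x)}+\int m_h(a,x')\,u^k_{n_h(x')}\,dx' .
\end{equation}
Since $v/Z^{12}\to1$, we may rescale one $z_i$ at each base point by $1+o(1)$ so that
$\prod z_i=n_h(a)$ exactly. The function $\phi_x$ then has mass $k(k-m_h(a,x))$ and logarithmic
moments $(k-m_h(a,x))\ell_\sigma(x)$. Let $\theta_x$ be the function given by Lemma
\ref{fred}(2), and put
\[
c^\flat=\Delta-\sum_i\mu_{\fa_i}+\Big(\sum_j\theta_x(z_j)\Big)\mu .
\]
In the last term, $(x,z_1,\dots,z_k)$ are the variables of $\mu$.

\begin{prop}\label{exact}
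For a typical sample, the following hold.
\begin{enumerate}
\item There is a cycle $c$ such that $c-c^\flat$ is supported on $\cE$ and has total variation
$o(1)$.
\item For every $e\in\cE$, there is a cycle $\delta_e-\lambda_e$ with
$|\lambda_e|\ll\mu+\sum_\fa\mu_\fa$, where $\fa$ runs over the roots of $e$.
\end{enumerate}
\end{prop}

\begin{proof}
For the measures considered here, annihilating $j$ is the same as annihilating $1$. Suppose that
$|\Theta|\leq1$ on $\cE$. By Lemma \ref{apriori}, $f$ is bounded and $\theta$ is bounded on $\cG$.
We evaluate $c^\flat(\Theta)$ using Lemma \ref{typ}.

The $x$-marginal of $c^\flat$ is asymptotically $\delta_a-m_h(a,x)\,dx$, which annihilates $f$.
The base roots cancel between $\Delta$ and the $\mu_{\fa_i}$. The other roots have asymptotic
density $\int\big(\phi_x-\sum_iu^{k-1}_{n_h(x)/z_i}\big)dx=0$ with respect to $\rho$. Thus
$|c^\flat(\Theta)|=o(\sup_\cE|\Theta|)$, and (1) follows from the Hahn--Banach theorem.

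Similarly, Lemma \ref{apriori} bounds $|\Theta(e)|$ by a constant times the norm of $\Theta$ in
$L^1(\mu+\sum_\fa\mu_\fa)$. This gives (2).
\end{proof}

\section{Proof of the main theorem}\label{sec4}

In this section we prove Proposition \ref{key} by a compactness argument, and deduce Theorem
\ref{main}.

\subsection{Normalization}
Call $(a,b)$ \emph{good} if it is not bad. Call $(a,b,\alpha)$ good if moreover
$\alpha\nmid[a,b]$. If $(a,b)$ is good, then all the triples occurring in \eqref{T} are good,
because the values on the two sides are coprime. Define a seminorm on solutions as the maximum of
$|w|$ and of the absolute values of $\psi,\Psi_X,\Psi_Y$ at good arguments.

Suppose that Proposition \ref{key} fails for a sequence $Z\to\infty$. Then there are solutions of
seminorm at most $2$, at distance $1$ from the subspace of solutions with $w=0$. That subspace
contains the following solutions, together with their analogues for $\Psi_Y$; the components not
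mentioned are zero.
\begin{itemize}
\item $\Psi_X=\theta(a,\alpha)+\theta'(b,\alpha,a\bmod\alpha)$;
\item $\Psi_X=G(a,b)$ and $\psi=-k(a)G(a,b)$;
\item $\psi=\theta(a)+\theta'(b)+j(a)\theta''(b)$.
\end{itemize}
We shall subtract such solutions and prove that what remains has seminorm $o(1)$. This will be a
contradiction. In all averages, the values at arguments which are not good are replaced by zero.

Let $\mathcal C_\alpha$ denote the mean over the points of $\cX_1$ congruent to $a$ modulo
$\alpha$, and put $\mathcal A=\E_\alpha\mathcal C_\alpha$. The Chinese remainder theorem gives
\begin{equation}\label{crt}
\mathcal C_{\alpha'}\mathcal C_\alpha=\E_{x\in\cX_1}+o(1)\qquad(\alpha'\neq\alpha)
\end{equation}
uniformly on bounded functions. The analogous statement holds with continuous weights.

First subtract from $\Psi_X$ its mean over $b$. Then put $G=\E_\alpha(1-\mathcal C_\alpha)\Psi_X$,
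and replace $\Psi_X$ by $(1-\mathcal C_\alpha)(\Psi_X-G-\mathcal AG)$, adjusting $\psi$. The mean
of the new function over $\alpha$ is $\mathcal A^2G+o(1)=o(1)$. Thus, uniformly,
\begin{equation}\label{centre}
\mathcal C_\alpha\Psi_X=o(1),\qquad \E_\alpha\Psi_X=o(1),\qquad \E_b\Psi_X=o(1).
\end{equation}
We do the same for $\Psi_Y$. Finally, we arrange that $\psi(a_0,\cdot)=\psi(a_2,\cdot)$, and that
$\psi$ has mean $o(1)$ over $\cX_1$ and over $\cY$. The seminorm remains bounded.

\subsection{An averaged identity}
For a typical sample, $T$ is bounded on $\cE_X\times\cE_Y$, including the bad pairs. Indeed, let
$S$ be its supremum there. Proposition \ref{exact}(2) gives
\[
T(e,e')=T(\lambda_e,e')+T(e,\lambda_{e'})-T(\lambda_e,\lambda_{e'}).
\]
In each term the bad pairs have mass $O(L^{-8})$, by Lemma \ref{sparse}. So $S\leq O(1)+o(1)S$.
Pairs involving a base point are good by construction. Proposition \ref{exact}(1) therefore gives
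\begin{equation}\label{flat}
(c^\flat_X\otimes c^\flat_Y)(T)=o(1).
\end{equation}

To take the expectation of \eqref{flat}, we define three operations on the $X$-variables of
\eqref{T}. In them, a prime with a given law of position is drawn from all of $\cP$, weighted by
the density of that law.
\begin{itemize}
\item $I$ evaluates at the base point and its primes $\alpha_i$.
\item $J$ averages over $x\in\cX_1$ with weight $m_h(a,x)$, using $k$ primes whose positions have
law $\pi^k_{n_h(x)}$.
\item $K=\sum_i(\mathcal C_{\alpha_i}-\E_{x\in\cX_1})$, where the $i$-th term uses only $k-1$
primes, whose positions have law $\pi^{k-1}_{n_h(x)/z_i}$.
\end{itemize}

\begin{lm}\label{average}
Let $h$ and the positions of the base primes have law proportional to $g_0g_1\,dh\prod\pi$. Let
these primes be independent and uniform given their positions, except for a prescribed one. Then,
uniformly in the base points and the prescribed prime,
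\[
\E\,\big[(I-J-K)_X\otimes(I-J-K)_Y\big]\,T=o(1).
\]
\end{lm}

\begin{proof}
Replace $T$ by zero on the bad pairs. By Lemma \ref{corr}, the products of the total masses of the
measures on the two sides have bounded second moments. So in taking the expectation of
\eqref{flat} we may include the atypical samples, and drop the restriction to $\cE$.

Since $T$ is additive in the primes, each resulting term involves the base points, at most one
further point on each side, and at most four individual primes. We mark these primes and apply
Lemma \ref{corr}. The measure $\mu_{\fa_i}$ gives the $\mathcal C_{\alpha_i}$-part of $K$, and
also the term $\mathcal C_{\alpha_i}\Psi_X(\cdot,\cdot,\alpha_i)$. The first two terms of
\eqref{phi} give the remaining part of $K$ and the operation $J$. The third gives an average of
$\E_x\Psi_X(x,\cdot,\alpha)$. The two extra terms are $o(1)$ by \eqref{centre}. The $Y$-side is
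treated in the same way.
\end{proof}

\subsection{Passage to the limit}
We take limits along an ultrafilter. A \emph{probe} on the $X$-side is a sequence, indexed by $Z$,
of objects of one of the following kinds:
\begin{itemize}
\item level $0$: the uniform measure on $\cX_1$ (we denote this probe by $0$);
\item level $1$: the uniform measure on a class modulo one prime;
\item level $2$: a point of $\cX_1$, or $*$;
\item level $3$: such a point, with a prescribed first prime.
\end{itemize}
Probes on the $Y$-side are defined in the same way. We consider the pairs $(\lambda,\lambda')$ in
which at most one probe has level $3$, and which are good if both levels are at least $2$.

For levels at most $2$, we average the data against continuous functions of the positions. The
weak limits are bounded measurable functions $\psi(x,y)$, $\Psi_X(x,y,z)$, $\Psi_Y(x,y,z')$ and
$w$. For a probe of level $2$, the position is a single point, or two points in the case of $*$.
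Substituting these limits in \eqref{T} gives a function $T^{\lambda\lambda'}$. At level $3$ there
is in addition the limit of $\Psi$ at the prescribed prime.

We prove that all these limits vanish, by induction on the sum of the levels. This will finish the
proof of Proposition \ref{key}, because the arguments at which the seminorm is attained define
probes.

Average Lemma \ref{average} over $(\lambda,\lambda')$ against continuous functions. If $\lambda$
has level at most $1$, the terms containing $K_X$ vanish by \eqref{crt}. If $\lambda$ has higher
level, these terms involve only $X$-probes of level at most $1$. The same alternative applies to
$K_Y$. So all the terms containing $K_X$ or $K_Y$ vanish, by \eqref{crt} or by induction. As $g_0$
and $g_1$ are arbitrary, we get
\begin{equation}\label{limit}
T^{\lambda\lambda'}-J_XT^{0\lambda'}-J_YT^{\lambda0}+J_XJ_YT^{00}=0
\end{equation}
for every $h\in\cU$ and almost all positions.

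\smallskip
\emph{Step 1: the pair $(0,0)$, dependence on the primes.} By \eqref{limit} and Lemma
\ref{fred}(1), $(1-J_Y)\Psi_X$ is affine in the $\log|z_\sigma|$. So if $g(z)$ is orthogonal to the
affine functions, then $\int\Psi_X(x,\cdot,z)g(z)\,dz$ lies in every $V_Y(h)$. It is therefore
constant, and zero by \eqref{centre}. Hence $\Psi_X$ is affine in the $\log|z_\sigma|$, and the
same holds for $\Psi_Y$. We obtain
\begin{equation}\label{shape}
T^{00}=\psi_0(x,y)+\sum_\sigma\psi_\sigma(x,y)\ell_\sigma(x)
+\sum_\sigma\psi'_\sigma(x,y)\ell_\sigma(y)-R_w(x,y,h).
\end{equation}
The coefficients do not depend on $h$, and they have mean zero in each variable.

Let $N=\dim V_X(h)$ and $N'=\dim V_Y(h)$. Take generic points $x_0,\dots,x_N$ and
$y_0,\dots,y_{N'}$. Let $(c_i)$, with $c_0=1$, be the linear relation between the evaluations at
the $x_i$ on $V_X(h)$, and define $(c'_j)$ similarly. The $c_i$ and $c'_j$ are rational functions
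of the logarithms $\log|x_{i,\sigma}-\xi|$ and $\log|y_{j,\sigma}-\eta|$. By \eqref{limit}, for
almost all choices of the points,
\begin{equation}\label{grid}
\sum_{i,j}c_ic'_j\,T^{00}(x_i,y_j,h)=0.
\end{equation}
This holds for a countable dense set of $h$, and so identically in $h$ by continuity.

\smallskip
\emph{Step 2: the pair $(0,0)$, vanishing of $w$.} Fix $\sigma$ and vary one root $\tau$ of
$h_\sigma$. The identity \eqref{grid} is real analytic, so we may fix $\bar\tau$ and continue it
analytically in $\tau$. Let $\gamma$ and $\gamma'$ be loops which follow a path, turn once around
$p(x_0)_\sigma$ and $q(y_0)_\sigma$ respectively, and return along the same path. They do not
permute the zeros $\xi$ and $\eta$, and they add constants to the logarithms. So their commutator
fixes every logarithm in \eqref{grid}.

With $\bar u$ fixed, $2iD(u)$ is $\mathrm{Li}_2(u)+\frac12\log u\log(1-u)$ plus an affine function
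of $\log u$ and $\log(1-u)$. So the commutator of two loops in the variable $\xi$ changes
$D\big(\frac{\zeta-a}{\zeta-\xi}\big)$ by a nonzero constant $\kappa$ times the determinant of
their winding numbers around $a$ and $\zeta$. Hence only the term $i=j=0$ of \eqref{grid} changes.

Let $P\in C_\sigma(\C)$ lie above $x_0$, and let $P'$ lie above $y_0$. Since $C_\sigma$ is
connected, we can choose the two paths so that their lifts from one point $P_\tau$ above $\tau$ end
at $P$ and $P'$. Then exactly two terms of \eqref{Rw} change:
\begin{itemize}
\item the term with $z=P'$ and $\xi=x(P_\tau)$, by $\kappa w(P')$;
\item the term with $z=P$ and $\eta=y(P_\tau)$, by $-\kappa w(P)$.
\end{itemize}
Thus $w(P)=w(P')$ for all such $P$ and $P'$. Since $w$ has sum zero above $x_0$, we get $w=0$.

\smallskip
\emph{Step 3: the pair $(0,0)$, the other coefficients.} We can now write \eqref{grid} as
\[
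\sum_jc'_jT^{00}(x_0,y_j,h)=b_0+\sum_{\sigma,\xi}b_{\sigma,\xi}\log|x_{0,\sigma}-\xi|,
\]
where $b_0$ and the $b_{\sigma,\xi}$ do not involve $x_0$. Choose $\gamma$ so that a given zero
$\xi$ turns around $x_{0,\sigma}$. Continuation along $\gamma$ gives
$\sum_jc'_j\psi_\sigma(x_0,y_j)=b_{\sigma,\xi}$, which does not depend on $x_0$. So the difference
of $\psi_\sigma(x,\cdot)$ at two generic points $x$ lies in every $V_Y(h)$, and is constant. Since
both means of $\psi_\sigma$ vanish, $\psi_\sigma=0$. By symmetry, $\psi'_\sigma=0$. All the
$b_{\sigma,\xi}$ are then zero, and the same argument with $b_0$ gives $\psi_0=0$. By
\eqref{centre}, the limits of $\Psi_X,\Psi_Y$ and $\psi$ all vanish.

\smallskip
\emph{Step 4: the pairs $(\lambda,0)$, with $\lambda$ of level $1$ or $2$.} Now \eqref{limit} says
that $T^{\lambda0}(x,\cdot,h)\in V_Y(h)$. As in Step 1, $T^{\lambda0}$ has the form \eqref{shape},
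with coefficients of mean zero in $y$. We have $\sum_jc_j'T^{\lambda0}(x,y_j,h)=0$.

The commutator of Step 2 shows that $w=0$ above $x$. A loop around $p(x)_\sigma$ shows that
$\psi_\sigma(x,\cdot)$ lies in every $V_Y(h)$, so it is zero. A loop around $q(y_0)_\sigma$ shows
that $\psi'_\sigma(x,y_0)$ does not depend on $y_0$, so it is zero. Finally $\psi_0(x,\cdot)$ lies
in every $V_Y(h)$, so it is zero. For the point $*$ we turn separately around the $t$-values of
$a_0$ and $a_2$. They are distinct in the limit, because $1\notin p(\Omega_X)$. The pairs
$(0,\lambda')$ are treated symmetrically.

\smallskip
\emph{Step 5: the remaining pairs.} If both levels are $1$ or $2$, then \eqref{limit} reads
$T^{\lambda\lambda'}=0$, and $w=0$ by Step 4. Lemma \ref{fred}(1) gives the form \eqref{shape}.
The values of $h$ at the distinct $t$-values involved vary independently, so all the coefficients
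vanish.

If $\lambda$ has level $3$, then by induction $T^{\lambda\lambda'}$ reduces to the limit of
$\Psi_X$ at the prescribed prime. For $\lambda'=0$, this function of $y$ lies in every $V_Y(h)$ and
has mean zero, so it vanishes. For the other $\lambda'$ it then vanishes by \eqref{limit}. The case
where $\lambda'$ has level $3$ is symmetric. This completes the induction and proves Proposition
\ref{key}. \qed

\subsection{Conclusion}
For a smooth projective curve over $\Qb$, consider the property
\begin{equation}\label{star}
\Pic^0(C)\cdot K_3(\Qb)=0\quad\text{in }K_3(C)_\Q .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
First let $C$ be as in Section \ref{twodec}, and let $P,P'$ lie in the chosen fibre $x=0$. We may
take $F$ to contain their coordinates and to be as large as we wish. By Lemma \ref{sumzero} and
Proposition \ref{key}, every reciprocity function is constant on the fibre of $C_\sigma$ above
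$a_0=0$. By Lemma \ref{dual}, $([P]-[P'])\cdot K_3(\Qb)=0$.

Every divisor class has a representative supported outside $t^{-1}(\Sigma)$. Modulo differences of
points in one fibre, $(\deg x)[P]$ is a full fibre of $x$, and all fibres are linearly equivalent.
So these differences span $\Pic^0(C_{\Qb})_\Q$, and \eqref{star} holds. By the projection formula,
it also holds for every curve dominated by $C$.

Now let $C/F$ satisfy \eqref{star} over $\Qb$, and let $(\beta_P)$ lie in the kernel of $N$. The
image of $(\beta_P)$ in $K_3(C_{\Qb})_\Q$ is a sum $\sum[Q]\cdot\beta_Q$ over geometric points,
with $\sum\beta_Q=0$. It vanishes by \eqref{star}. The map $K_3(C)_\Q\to K_3(C_{\Qb})_\Q$ is
injective, by transfer. So the localization sequence shows that $(\beta_P)$ lies in the image of
$\partial$. Exactness on the left follows from $K_4(F(P))_\Q=0$ \cite{Bor}, and $N$ is rationally
surjective.
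\end{proof}

\section{Applications}\label{sec5}

\subsection{Curves of small gonality}

\begin{cor}\label{curves}
The conclusion of Theorem \ref{main} holds in each of the following cases.
\begin{enumerate}
\item The curve $C_{\Qb}$ is a cyclic cover of $\mathbb P^1$.
\item The curve $C_{\Qb}$ has gonality at most $4$.
\item All the simple factors of the Jacobian of $C_{\Qb}$ have dimension at most $3$.
\end{enumerate}
For these curves, and for those of Theorem \ref{main}, the map $K_3(U)_\Q\to K_3(F(C))_\Q$ is
injective for every nonempty affine open $U\subset C$.
\end{cor}

\begin{proof}
A cyclic cover has an equation $x^n=q(y)$. In case (2), let $K/\Qb(y)$ have degree $n\leq4$. By
(1), we may assume that $n=3$ or $4$. Choose $z\neq0$ of trace zero. If $n=4$, we can also require
$\mathrm{Tr}(z^2)=0$, by Tsen's theorem. The characteristic polynomial of $z$ is then $X^n+aX+b$
with $b\neq0$. It is not a proper power, so $z$ generates $K$. If $a=0$, we are in case (1).
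Otherwise $x=az/b$ satisfies
\[
\frac{x^n}{x+1}=-\frac{a^n}{b^{n-1}}\in\Qb(y).
\]

For (3), every simple abelian variety of dimension at most $3$ over $\Qb$ is isogenous to the
Jacobian of a curve of genus at most $3$. So $\Pic^0(C_{\Qb})_\Q$ is spanned by the images, under
correspondences, of divisor classes of degree zero on curves satisfying \eqref{star}.
Correspondences commute with multiplication by $K_3(\Qb)$, so $C$ satisfies \eqref{star}.

Finally, an element of the kernel of $K_3(U)_\Q\to K_3(F(C))_\Q$ comes from a family
$(\beta_P)_{P\in U}$. We add a component at a point outside $U$ to make its norm zero. The family
then lies in the image of $\partial$, so the element is zero.
\end{proof}

\subsection{$K3$ surfaces and abelian varieties}

\begin{cor}
Let $V$ be a $K3$ surface, or an abelian variety of dimension at most $3$, over a number field
$F$. Then the push-forward to $F$ identifies the image of
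$\bigoplus_{P}K_3(F(P))_\Q\to K_3(V)_\Q$ with $K_3(F)_\Q$, where $P$ runs over the closed points
of $V$. The dimension of this image is therefore the number of complex places of $F$.
\end{cor}

\begin{proof}
As in the proof of Theorem \ref{main}, it suffices to show that $[P]\cdot\beta$ does not depend on
$P\in V(\Qb)$, for $\beta\in K_3(\Qb)$. By Corollary \ref{curves}, it is constant along every curve
of geometric genus at most $6$. So it is enough to join any two points by a chain of such curves.

On a $K3$ surface, every point lies on a curve of geometric genus at most $1$. This curve meets a
fixed ample divisor whose components are rational (see \cite{BV}). An abelian variety of dimension
at most $3$ is generated by curves of geometric genus at most $3$, and their translates give the
required chains. The last assertion is Borel's theorem.
\end{proof}

\end{document}
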